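\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Cov}{Cov}

\title{Random Projected Entangled Pair States:\\ Spectral Gaps and Efficient Contraction}
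\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A projected entangled pair state (PEPS) is a quantum state on a lattice given by one tensor per site, with physical dimension $d$ and bond dimension $D$. We study PEPS with Gaussian tensors on the $k$-dimensional torus, for every $d\ge2$ and every $D$ above a constant depending only on $k$. When all sites carry the same tensor, we prove that with high probability the state is the unique ground state of a parent Hamiltonian whose gap is uniform in the system size. For identical and for independent tensors, we prove that correlations decay exponentially, and that in two dimensions the norm and local expectation values can be approximated in polynomial time. Earlier proofs needed $d$ to be at least a power of $D$ or to grow with the system size.

Our method comes from the norm bounds for graph matrices. We expand the Gram matrix of a block of side $O(\log D)$ into shapes and bound each shape by a separator. This shows that the Gram matrix is close to a tensor product of operators located at the corners of the block.
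\end{abstract}

\section{Introduction}

\subsection{Background on PEPS}

PEPS \cite{VC} are a standard ansatz for ground states of lattice systems in two or more dimensions. A PEPS can have power-law correlations \cite{VWPC}, and contracting one is $\#\mathsf P$-hard \cite{SWVC}. A basic question is whether such behavior is typical. Does a random PEPS have a gapped parent Hamiltonian, do its correlations decay, and can it be contracted efficiently? The closest earlier results are the following.
\begin{enumerate}
\item Lancien and P\'erez-Garc\'ia \cite{LPG} studied the first two questions for translation-invariant Gaussian PEPS on the square lattice. They obtained positive results in two regimes:
\begin{enumerate}
\item The parent Hamiltonian is gapped if the physical dimension $d$ exceeds a large power of the bond dimension $D$.
\item The transfer operator is gapped if $d$ and $D$ grow as suitable powers of the system size.
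\end{enumerate}
\item If each tensor is close to an isometry from its bond indices to its physical index, then perturbative arguments give a gap \cite{SPC} and efficient algorithms \cite{HWM}. In $k$ dimensions this requires $d\ge D^{2k}$.
\item Haferkamp, Hangleiter, Eisert and Gluza \cite{HHEG} proved that \emph{exact} contraction is hard on average.
\item Gonz\'alez-Garc\'ia et al.\ \cite{GG} predicted that the norm and correlation functions of a random two-dimensional PEPS can nevertheless be \emph{approximated} efficiently. Their evidence is a replica calculation and numerical experiments.
\end{enumerate}
In applications $d$ is fixed by the physical system, for instance $d=2$ for qubits, and $D$ is taken large. To our knowledge, all three questions were open in this regime.

\subsection{Properties of random PEPS}

We answer the three questions for every $d\ge2$ and every $D\ge D_0$, where $D_0$ depends only on the lattice dimension. The precise statements are Theorems~\ref{thm:ti} and~\ref{thm:ind}.
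\begin{enumerate}
\item With high probability, the parent Hamiltonian of range $O(\log D)$ of a translation-invariant Gaussian PEPS has a unique ground state and a gap that is uniform in the system size.
\item Correlations decay exponentially, at a rate that depends only on the lattice dimension.
\item In two dimensions, the norm and local expectation values can be approximated in polynomial time for fixed $d$ and $D$.
\end{enumerate}
The last two statements also hold for independent tensors. This proves the prediction of \cite{GG} for large bond dimension. Our constant $D_0$ is very large, and we prove nothing about small bond dimensions.

\subsection{The role of graph matrices}

Ahn, Medarametla and Potechin \cite{AMP} analyze a matrix with polynomial entries by splitting it into pieces indexed by \emph{shapes}. They use the trace power method to show that a minimum separator controls the norm of each piece, and they certify this with disjoint paths. We apply this plan to the Gram matrix of a block of tensors. The disjoint paths are the rows of the block.

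The bounds of \cite{AMP} and their refinements \cite{BLNH,XFQT} are designed for shapes of fixed size. The same is true of the min-cut asymptotics for random tensor networks \cite{HNQ,Has}. Our shapes grow with $D$, and each site gains only a factor $d^{-1/2}$, so we cannot afford to lose an unspecified constant per site. We show that the loss is instead subexponential in the number of sites, apart from factors that are paid for by powers of $D$.

We also borrow several other ideas. Splitting a variable into creation and annihilation parts is a standard tool in free probability and operator space theory \cite{VDN,HP}. The principle that a factorizing boundary operator gives a gap appears in the work of Kastoryano, Lucia and P\'erez-Garc\'ia \cite{KLP}. Our gap estimate squares the Hamiltonian as in \cite{Kna,FNW}, and our decay estimate uses the classical device of expanding two copies of a system.

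\subsection{Notation}

We fix the lattice dimension $k\ge2$. The letters $C,c$ denote positive constants that depend only on $k$ and may change from line to line. We always assume that $D$ is large in terms of $k$, and $o(1)$ refers to $D\to\infty$, uniformly in $d\ge2$. We write $\norm{\cdot}$ for the operator norm and $\preceq$ for the positive semidefinite order. Lattice distances are taken in the maximum norm. Throughout,
\[
\ell=\lceil 8k\log_2D\rceil,\qquad m_0=\lfloor\tfrac1{20}\log_2D\rfloor,\qquad \delta=D^{-1/100}.
\]

\section{Random PEPS and their Gram matrices}

\subsection{Definition of random PEPS}

Give each site $x$ of the torus $\ZZ_n^k$ one register $\CC^D$ for each of its $2k$ edges. On the two registers of an edge $e$, put the unit vector $\omega_e=D^{-1/2}\sum_{i=1}^D|ii\rangle$.

\begin{definition}[Random PEPS]
For each site $x$, let $A_x:(\CC^D)^{\otimes 2k}\to\CC^d$ have independent standard complex Gaussian entries. The associated PEPS is
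\[
\Psi=\Big(\bigotimes_x d^{-1/2}A_x\Big)\bigotimes_e\omega_e .
\]
In the \emph{invariant model} all $A_x$ equal one random tensor $A$. In the \emph{independent model} the $A_x$ are independent.
\end{definition}

The vector $\Psi$ is a nonzero polynomial in the entries, so $\Psi\ne0$ almost surely. A \emph{local observable} is a Hermitian operator $O$ with $\norm O\le1$ that acts on the physical spaces of a box of side $\ell$. We write $\langle O\rangle=\langle\Psi,O\Psi\rangle/\norm\Psi^2$ and $\Cov(O,O')=\langle OO'\rangle-\langle O\rangle\langle O'\rangle$.

For a box $B$, let $E(B)$ be its set of internal edges. Let $\cH_B$ be the tensor product of the registers of $B$ on the edges that leave $B$. Inserting $\omega_e$ for $e\in E(B)$ and applying $d^{-1/2}A_x$ for $x\in B$ defines a map
\[
T_B:\cH_B\to(\CC^d)^{\otimes B}.
\]
Its \emph{Gram matrix} is $\rho_B=T_B^*T_B$.

\begin{definition}[Parent Hamiltonian]
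The parent Hamiltonian is $H=\sum_Bh_B$. The sum is over all cubes $B$ of side $4\ell$, and $h_B$ projects onto the orthogonal complement of the range of $T_B$.
\end{definition}

For fixed $d$, the map $T_B$ of a cube of side $L$ can be injective only if $L\ge2k\log_dD$. So $\ell$ has the order of the smallest scale at which injectivity is possible.

\subsection{Main results}

\begin{theorem}[Invariant model]\label{thm:ti}
For every $k\ge2$ there are $D_0,c>0$ with the following property. If $d\ge2$ and $D\ge D_0$, then with probability at least $1-1/D$ the following statements hold simultaneously for all $n\ge8\ell$.
\begin{enumerate}
\item The kernel of $H$ is spanned by $\Psi$, and all other eigenvalues of $H$ are at least $1/2$.
\item If $O,O'$ are local observables whose supports are at distance $t\ge12\ell$, then $|\Cov(O,O')|\le e^{-ct}$.
\item For $0<\epsilon<1/2$, a deterministic algorithm computes $\langle O\rangle$ within additive error $\epsilon$ in $\exp(O(\log^{k-1}(1/\epsilon)))$ arithmetic operations. It computes $\norm\Psi^2$ within a factor $e^{\pm\epsilon}$ in $\exp(O(\log^{k-1}(n/\epsilon)))$ operations.
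\end{enumerate}
The implied constants in the last item depend on $k,d,D$. For $k=2$ both running times are polynomial.
\end{theorem}

\begin{theorem}[Independent model]\label{thm:ind}
Let $d\ge2$, $D\ge D_0$ and $n\ge8\ell$. Local observables at distance $t\ge12\ell$ satisfy $\E|\Cov(O,O')|\le e^{-ct}$. Each algorithm of Theorem~\ref{thm:ti} achieves its accuracy with probability at least $1-\epsilon$ over the tensors, with the same running time.
\end{theorem}

\subsection{A motivating example}

For $S\subseteq B$, define $\rho_B(S)$ by replacing $d^{-1}A_x^*A_x$ with its mean, the identity, at every site $x\notin S$ in the formula for $\rho_B$. Then $\rho_B(B)=\rho_B$ and $\rho_B(\emptyset)=I$.

\begin{example}[One site]
Suppose that $j$ edges of a site $x$ leave $B$. Up to identity factors, $\rho_B(\{x\})$ is a normalized Wishart matrix of dimension $D^j$ with $dD^{2k-j}$ samples. If $j<k$, it is $I+o(1)$ with high probability. If $x$ is a corner, then $j=k$ and its spectrum fills the interval $[(1-d^{-1/2})^2,(1+d^{-1/2})^2]$.
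\end{example}

So for fixed $d$ we should not expect $T_B$ to be close to an isometry, however large $B$ is. Our main technical result says that the corners are the only obstruction.

\subsection{Factorization of Gram matrices}

\begin{definition}[Blocks and corners]
A \emph{block} is a box whose sides lie in $[\ell,2\ell]$. The \emph{depth} $i_j\ge1$ of a site in direction $j$ is its position counted from the nearer of the two faces perpendicular to $j$. Let $Y$ be the set of sites with $i_1\cdots i_k\le m_0$, and put $\sigma_B=\rho_B(Y)$. The block is \emph{good} if $\sigma_B\succ0$ and
\[
(1-\delta)\sigma_B\preceq\rho_B\preceq(1+\delta)\sigma_B .
\]
\end{definition}

The set $Y$ has one component at each of the $2^k$ corners. Hence $\sigma_B$ is a tensor product of $2^k$ corner operators and an identity.

\begin{theorem}[Corner factorization]\label{thm:factor}
In both models, each block is good with probability at least $1-D^{-2}$.
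\end{theorem}

\paragraph{Plan of the proof.}
\begin{enumerate}
\item Section~\ref{sec:trace} sets up the trace power method and bounds the norm of one shape.
\item Section~\ref{sec:chain} treats a chain of tensors and deduces a lower bound on $\sigma_B$.
\item Section~\ref{sec:count} counts shapes by following the rows of a block.
\item Section~\ref{sec:factor} proves Theorem~\ref{thm:factor}, and Section~\ref{sec:appl} deduces Theorems~\ref{thm:ti} and~\ref{thm:ind}.
\end{enumerate}

\section{The trace power method and shapes}\label{sec:trace}

\subsection{The trace power method}

Write $A_J$ for the independent Gaussian entries of the model. Let $\cF$ be the space of polynomials in the $A_J$ and $\bar A_J$, with inner product $\E[\bar fg]$. Let $\cF_N$ be the subspace of degree at most $N$. Put $a_J=\partial/\partial A_J$ and $b_J=\partial/\partial\bar A_J$. Gaussian integration by parts shows that the multiplication operators are
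\begin{equation}\label{eq:split}
A_J=a_J^*+b_J,\qquad \bar A_J=a_J+b_J^* .
\end{equation}
We use the standard identification of $\cF$ with a bosonic Fock space \cite{Jan}. The $a_J$ and $b_J$ annihilate orthonormal modes, and $\cF_N$ consists of the states with at most $N$ particles. If $M$ is a matrix whose entries are operators on $\cF$, let $\norm M_N$ be the norm of its compression to $\cF_N$.

\begin{lemma}[Trace power method]\label{lem:trace}
Let $M$ be an $r\times r$ Hermitian matrix whose entries are polynomials of degree at most $p$. If $N\ge pq$, then for all $t>0$,
\[
\pP[\norm M\ge t]\le r\,(\norm M_N/t)^{2q}.
\]
\end{lemma}
\begin{proof}
We have $\E\tr M^{2q}=\sum_{i=1}^r\norm{M^q(1\otimes|i\rangle)}^2$. The vectors $M^j(1\otimes|i\rangle)$ with $j\le q$ have degree at most $N$, so the sum is at most $r\norm M_N^{2q}$. Apply Markov's inequality.
\end{proof}

\begin{lemma}[One vertex]\label{lem:vertex}
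Let the operators $c_{oi}$ annihilate orthonormal modes, where $o$ takes $n_{\rm out}$ values. Put $X=\sum_{o,i}c_{oi}^*\otimes|o\rangle\langle i|$. Then $\norm{X^*X-n_{\rm out}I}_N\le N$, and hence
$\norm X_N=\norm{X^*}_N\le\sqrt{n_{\rm out}+N}$.
\end{lemma}
\begin{proof}
The commutation relations give
\[
X^*X=n_{\rm out}I+\sum_{o,i,i'}c_{oi'}^*c_{oi}\otimes|i\rangle\langle i'|.
\]
On states with $j$ particles, the last operator is a sum of $j$ terms. Each term projects one particle onto the span of the given modes and swaps its index $i$ with the matrix index. Each therefore has norm at most one.
\end{proof}

\subsection{Shapes}

Fix a block $B$. The matrix $\rho_B$ is $d^{-|B|}D^{-|E(B)|}$ times the contraction of a graph with two layers. The \emph{ket} layer has a vertex carrying $A_x$ for each $x\in B$, and the \emph{bra} layer has a vertex carrying $\bar A_x$. A \emph{physical edge} of dimension $d$ joins the two vertices of each site. Each layer has \emph{bond edges} of dimension $D$, namely its copies of the edges that meet $B$. Those that leave $B$ end at \emph{terminals}. The ket terminals carry the column index and the bra terminals carry the row index.

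\begin{definition}[Shapes]
A shape $\alpha$ consists of a partial matching between ket and bra vertices, and a label \emph{in} or \emph{out} on each unmatched vertex. Ket terminals are labeled in and bra terminals are labeled out. A site is \emph{idle} if its two vertices are matched to each other, and $S(\alpha)$ is the set of sites that are not idle. In the independent model, only vertices of the same site may be matched.

Define $M_\alpha$ by changing the formula for $\rho_B$ as follows. Replace each matched pair $A_J,\bar A_{J'}$ by $\mathbf 1_{J=J'}$. At each unmatched vertex, keep the annihilation part of \eqref{eq:split} if its label is in, and the creation part if its label is out. Place all annihilation operators on the right.
\end{definition}

Wick's theorem states that a product of the operators \eqref{eq:split} is the sum, over partial pairings, of the product of the covariances of the pairs times the normally ordered product of the remaining factors. Applied to $\rho_B$ and to $\sigma_B$, it gives
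\begin{equation}\label{eq:wick}
\rho_B=\sum_\alpha M_\alpha,\qquad \sigma_B=\sum_{\alpha:\,S(\alpha)\subseteq Y}M_\alpha .
\end{equation}

Erase each matched pair and join the corresponding edges of its two vertices. The edges then combine into \emph{wires}. Each wire is a physical wire or a bond wire. It is either closed, or it has two ends at unmatched vertices or terminals.

\begin{definition}[Weights]
Put $\gamma(w)=1$ if the wire $w$ is closed, $\gamma(w)=1/2$ if its ends have the same label, and $\gamma(w)=0$ otherwise. Define
\[
\wt(\alpha)=d^{-|B|}D^{-|E(B)|}\prod_w(\dim w)^{\gamma(w)} .
\]
Join two unmatched vertices if they are neighbors in one layer and have the same label. Let $\kappa(\alpha)$ be the number of components of the resulting graph.
\end{definition}

The wires with $\gamma=0$ separate the column index from the row index. As in \cite{AMP}, an index in the separator contributes nothing, an isolated index contributes its dimension, and any other index contributes the square root of its dimension.

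\begin{lemma}[Norm bound for a shape]\label{lem:shape}
$\norm{M_\alpha}_N\le(1+N/D)^{|B|}\,(1+N)^{\kappa(\alpha)/2}\,\wt(\alpha)$.
\end{lemma}
\begin{proof}
Choose a rooted spanning tree in each of the $\kappa(\alpha)$ components. List the in terminals, then the in vertices, then the out vertices, and then the out terminals. Among in vertices put parents before children, and among out vertices put parents after children.

A closed wire contributes its dimension. A wire joining two terminals with the same label is a vector or covector of norm $\sqrt D$. A wire with both ends at one vertex sums $D$ modes of that vertex, which gives $\sqrt D$ times a new orthonormal family of modes.

Direct every other wire from its earlier end to its later end. The rest of the contraction is then a product of one operator per unmatched vertex, from its incoming wires to its outgoing wires. This product is normally ordered, so its compression to $\cF_N$ is the product of the compressions. By Lemma~\ref{lem:vertex}, an out vertex contributes at most $\sqrt{n'+N}$, where $n'$ is the product of the dimensions of its outgoing wires. An in vertex satisfies the same bound with its incoming wires.

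Each directed wire with $\gamma=1/2$ is counted in exactly one $n'$, and no wire with $\gamma=0$ is counted. At a vertex that is not a root, the wire to its parent is counted, so $n'+N\le n'(1+N/D)$. At a root, $n'+N\le n'(1+N)$. There are at most $2|B|$ vertices, and the bound follows.
\end{proof}

\section{Warm-up: a chain of tensors}\label{sec:chain}

Fix a corner of $B$. View $G_x=(dD^k)^{-1/2}A_x$ as a \emph{gate}. Its inputs are the $k$ bond edges of $x$ that point toward the corner. Its outputs are the other $k$ bond edges and the physical edge. The corner operator in $\sigma_B$ is $W^*W$, where $W$ is the circuit formed by the gates in that component of $Y$. Indeed, each output bond lies in $E(B)$ and so carries a factor $1/D$, and a bond to a site outside $Y$ is traced out.

We first consider $s$ consecutive gates $G_1,\dots,G_s$ along one direction. One output of $G_j$ is an input of $G_{j+1}$. We extend each gate by the identity on the other wires.

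\begin{lemma}\label{lem:chain}
Let $s\le m_0$ and $T=G_s\cdots G_1$. In both models, $T^*T\succeq I/5000$ with probability at least $1-\exp(-D^{1/20})$.
\end{lemma}
\begin{proof}
Put $q=\lceil D^{1/5}\rceil$, $N=2sq+s$ and $\eta=2/D$. By \eqref{eq:split}, $G_j=L_j+d^{-1/2}R_j$, where
\[
L_j=(dD^k)^{-1/2}\sum_{o,i}a_{oi}^*\otimes|o\rangle\langle i|,\qquad
R_j=D^{-k/2}\sum_{o,i}b_{oi}\otimes|o\rangle\langle i|
\]
use the modes and wires of the $j$th gate. Compress all these operators to $\cF_N$. We claim that
\begin{equation}\label{eq:rel}
\norm{L_j},\ \norm{R_j}\le1+\eta,\qquad \norm{L_j^*L_j-I}_{N-1}\le\eta,\qquad \norm{R_{j+1}L_j}\le\eta .
\end{equation}
The first two statements follow from Lemma~\ref{lem:vertex}. For the third, recall that $a^*$ commutes with $b$, even when the two gates use the same tensor. We may therefore apply the annihilation operator first and reverse the shared wire. Lemma~\ref{lem:vertex} then gives the bound
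\[
\Big(\frac{D^{k-1}+N}{D^k}\Big)^{1/2}\Big(\frac{dD^{k-1}+N}{dD^k}\Big)^{1/2}\le\frac2D .
\]

Put $R_{s+1}=Q_{s+1}=0$, and define $Q_j=d^{-1/2}L_j^*(I+Q_{j+1}R_{j+1})$. By the last part of \eqref{eq:rel}, the two terms of $Q_j^*=d^{-1/2}(L_j+R_{j+1}^*Q_{j+1}^*L_j)$ have nearly orthogonal ranges. Since $d\ge2$, this gives
\[
\norm{Q_j}^2\le\tfrac12(1+O(\eta))\big(1+\norm{Q_{j+1}}^2\big).
\]
Hence $\norm{Q_j}\le1+O(\eta)$ for all $j$.

Next, put $U_{s+1}=I$ and $U_j=L_j^*U_{j+1}G_j$. On $\cF_{N-1}$, \eqref{eq:rel} gives
\[
L_j^*(I+Q_{j+1}R_{j+1})G_j=I+Q_jR_j+O(\eta).
\]
Also $\norm{L_j}\norm{G_j}\le2$, and $G_j$ raises the degree by at most one. By downward induction on $j$,
\begin{equation}\label{eq:U}
U_j=I+Q_jR_j+O(2^{s}\eta)\quad\text{on }\cF_{N-(s-j+1)} .
\end{equation}
The error is $o(1)$, because $2^s\le D^{1/20}$.

Let $\psi$ be a unit vector of degree at most $N-s$, and put $\phi=G_1\psi$. By \eqref{eq:rel},
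\[
\norm\phi\le1+2^{-1/2}+o(1),\qquad \norm{L_1^*\phi}\ge1-2^{-1/2}-o(1).
\]
The row operator $(L_1\ \ R_2^*)$ has norm at most $1+o(1)$, so $\norm{L_1^*\phi}^2+\norm{R_2\phi}^2\le\norm\phi^2+o(1)$. Together with \eqref{eq:U}, this yields
\[
\norm{U_2\phi}\ge\norm\phi-\norm{R_2\phi}-o(1)\ge\frac{(1-2^{-1/2})^2}{2(1+2^{-1/2})}-o(1)>0.025-o(1).
\]
Since $U_2\phi=L_2^*\cdots L_s^*T\psi$, we obtain $\norm{T\psi}\ge1/50$. We also have $\norm{T\psi}\le2^s$. The compression does not affect $T\psi$, because $\psi$ has degree at most $N-s$.

The random matrix $M=4^sI-T^*T$ has degree $2s$ and dimension at most $D^{ks}$. We have shown that $\norm M_{2sq}\le4^s-1/2500$. By Lemma~\ref{lem:trace},
\[
\pP\big[\norm M\ge4^s-1/5000\big]\le D^{ks}\exp\Big(-\frac{2q}{5000\cdot4^s}\Big).
\]
As $4^s\le D^{1/10}$, this is at most $\exp(-D^{1/20})$.
\end{proof}

\begin{corollary}\label{cor:corner}
With probability at least $1-D^{-3}$, we have $\sigma_B\succeq D^{-o(1)}I$.
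\end{corollary}
\begin{proof}
We split each component of $Y$ into chains. A site whose largest depth is attained more than once forms a chain by itself. Call such a site \emph{tied}. Group the other sites according to the direction of their largest depth and the values of their other depths. Each group is a chain of at most $m_0$ sites.

Let $\mu(x)$ be the sum of the $k-1$ smallest depths of $x$. It is constant on each chain. Order the chains by $\mu$, with tied sites first among chains of equal $\mu$. Suppose that the gate at $x$ feeds the gate at $y$ in direction $j$. If the $j$th depth of $x$ is not a largest one, then $\mu(y)>\mu(x)$. If it is the unique largest one, then $x$ and $y$ lie in one chain. Otherwise $x$ is tied, $y$ is not, and $\mu(x)=\mu(y)$. So the circuit $W$ is the product of its chains in this order.

The $k-1$ smallest depths of a site of $Y$ have product at most $m_0^{1-1/k}$. Hence there are at most $Cm_0^{1-1/k}\log^{k}m_0=o(\log D)$ chains in all. Apply Lemma~\ref{lem:chain} to each chain and multiply the bounds.
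\end{proof}

\section{Counting shapes along rows}\label{sec:count}

Fix a shape $\alpha$ with $S=S(\alpha)$ and $m=|S|\ge1$. We show that $\alpha$ has a short description unless its weight is very small. Most of the work concerns matched pairs at different sites, which occur in the invariant model.

\begin{definition}[Types and walls]
An unmatched vertex is \emph{outer} if it has the same label as the terminals of its layer, and \emph{inner} otherwise. Terminals are outer. If the ket vertex at $x$ is matched to the bra vertex at $y$, both have \emph{type} $y-x\in\ZZ^k$, and they are \emph{displaced} if $y\ne x$. We regard outer and inner as two further types.

A bond edge is a \emph{wall} if its endpoints have different types. It is a \emph{cut} if exactly one endpoint is outer. For a set $F$ of bond edges, define:
\begin{enumerate}
\item $\cut(F)$, the number of cuts in $F$;
\item $v(F)$, the number of cuts in $F$ that have a displaced endpoint;
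\item $u(F)$, the number of other walls in $F$ that have a displaced endpoint.
\end{enumerate}
\end{definition}

We partition the bond edges in two ways, first into wires and then into lines.

\subsection{Wires}

For a bond wire $w$ with $L$ edges, put $\ex(w)=L/2-\gamma(w)-\cut(w)/2$.

\begin{lemma}\label{lem:wire}
The number $\ex(w)$ is a nonnegative integer, and $u(w)\le v(w)+5\ex(w)$.
\end{lemma}
\begin{proof}
The edges of $w$ are parallel and alternate between the layers.

Suppose that $w$ is closed. Then $L$ is even, there are no cuts, and $\ex(w)=L/2-1$. If $L=2$, the two matched pairs have the same type, so $u(w)=0$. If $L\ge4$, then $u(w)\le L\le4\ex(w)$.

If $w$ is not closed and $L=1$, then $\ex(w)=u(w)=0$.

Suppose that $w$ is not closed and $L\ge2$. Then $\cut(w)$ is the number of outer ends. The ends lie in the same layer exactly when $L$ is odd. This determines $\gamma(w)$ and gives the following values of $\ex(w)$:
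\[
\begin{array}{c|ccc}
 & \cut(w)=0 & \cut(w)=1 & \cut(w)=2\\ \hline
L\text{ even} & L/2 & L/2-1 & L/2-1\\
L\text{ odd} & (L-1)/2 & (L-1)/2 & (L-3)/2
\end{array}
\]
If $\ex(w)\ge1$, then $u(w)\le L\le2\ex(w)+3\le5\ex(w)$. Otherwise either $L=2$ and $\cut(w)\ge1$, or $L=3$ and $\cut(w)=2$. In both cases at most one edge is not a cut, and every matched pair on $w$ meets a cut of $w$. Hence $u(w)\le v(w)$.
\end{proof}

\subsection{Lines}

A \emph{row} is a maximal segment of $B$ parallel to one of the $k$ axes. Its copy in either layer, from terminal to terminal, is a \emph{line}. A line is \emph{full} if its row has no idle site. The number $f$ of full lines satisfies
\begin{equation}\label{eq:full}
f\le2km/\ell\le4k\,m^{1-1/k},
\end{equation}
since each site lies in $2k$ lines and $m\le(2\ell)^k$.

Every line $\lambda$ has an even number of cuts, and it has at least two unless it is full. Put $r_1(\lambda)=\max\{\cut(\lambda)-2,0\}$. The \emph{excess} of $\alpha$ is the nonnegative integer
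\[
g=\sum_w\ex(w)+\frac12\sum_\lambda r_1(\lambda).
\]

\begin{lemma}\label{lem:weight}
$\wt(\alpha)\le2^{-m/4}D^{-g}$.
\end{lemma}
\begin{proof}
A physical wire with $L$ edges contributes $d^{\gamma-L}$, once we include its share of the normalization. This equals $1$ for the wire of an idle site, and it is at most $d^{-L/2}$ for any other wire. So the power of $d$ in $\wt(\alpha)$ is at most $2^{-m/2}$.

Each line has two terminal edges. Thus half the number of bond edges equals $|E(B)|$ plus the number of lines. It follows that the exponent of $D$ is
\[
-\sum_w\ex(w)-\frac12\sum_\lambda(\cut(\lambda)-2)\le-g+f .
\]
Finally, $D^f\le2^{m/4}$ by \eqref{eq:full} and the choice of $\ell$.
\end{proof}

A \emph{run} is a maximal interval of vertices of one type in a line.

\begin{lemma}\label{lem:rows}
One can assign a nonnegative integer \emph{defect} to each row so that:
\begin{enumerate}
\item The defects sum to at most $7g+2f$.
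\item The two lines of a row with defect $t$ contain at most $18+2t$ runs.
\item In a row with defect zero, every maximal interval of $S$ contains an end of the row.
\end{enumerate}
\end{lemma}
\begin{proof}
For each line put
\[
r_2(\lambda)=u(\lambda)-v(\lambda)+2r_1(\lambda)+2\cdot\mathbf 1_{\lambda\text{ is full}} .
\]
We claim that $r_2(\lambda)\ge0$. If $\lambda$ is full or has at least four cuts, this follows from $v(\lambda)\le\cut(\lambda)$. Otherwise the vertices that are not outer form one interval, and it contains an idle site. If the first vertex of this interval is displaced, then its run ends at a wall that is counted by $u(\lambda)$ and precedes the first idle site. The same holds at the other end. So $u(\lambda)\ge v(\lambda)$. The inequality is strict if $u(\lambda)$ also counts a wall that lies between two idle sites.

Let $r_3(\lambda)$ count the edges of $\lambda$ whose wire has two edges and two inner ends. Such a wire has $\ex(w)=1$. Define the defect of a row as the sum of $r_1+r_2+r_3$ over its two lines.

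For the first statement, Lemma~\ref{lem:wire} gives $\sum_\lambda r_2\le5g+2f$. Also $\sum_\lambda(r_1+r_3)\le2g$.

For the second, note that $\cut(\lambda)\le2+r_1(\lambda)$ and $u(\lambda)\le2+r_2(\lambda)$. Every remaining wall of $\lambda$ joins a vertex of an idle site to an inner vertex at some site $x$. Consider the parallel edge in the other line $\lambda'$ of the row. If the vertex of $\lambda'$ at $x$ is outer, that edge is a cut. If the vertex is displaced, that edge is counted by $u(\lambda')$. If it is inner, that edge is counted by $r_3(\lambda')$. So the two lines have at most $\sum(2\cut+2u+r_3)\le16+2t$ walls, and at most $18+2t$ runs.

For the third, suppose that a maximal interval of $S$ has idle sites on both sides, and let $x$ be its first site. If a vertex of $x$ is outer, its line has at least four cuts, so $r_1>0$. If both vertices are inner, then $r_3>0$. Otherwise some vertex of $x$ is displaced. Then $u$ counts a wall between two idle sites in its line, so that line has $r_1>0$ or $r_2>0$.
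\end{proof}

\begin{lemma}[Short descriptions]\label{lem:cover}
The vertices of the sites of $S$ can be covered by at most $C(m^{1-1/k}+g)$ runs. Moreover, if $g=0$ and $m\le m_0$, then $S\subseteq Y$.
\end{lemma}
\begin{proof}
Put $h=\lceil m^{1/k}\rceil$. The sites whose depths are all at most $h$ lie in at most $(2h)^{k-1}$ rows. Any other site of $S$ has depth greater than $h$ in some direction. By Lemma~\ref{lem:rows}, its row in that direction either has positive defect or contains more than $h$ sites of $S$. There are at most $7g+2f$ rows of the first kind and at most $km/h$ of the second. Take all runs of all these rows. Their number is bounded as claimed, by Lemma~\ref{lem:rows} and \eqref{eq:full}.

Now suppose that $g=0$ and $m\le m_0$. Then no line is full, so all defects vanish. Each maximal interval of $S$ in a row contains an end of the row and has length less than $\ell/2$. So $S$ is closed under moving a site toward the nearer face in any direction. If $S$ contains a site with depths $i_1,\dots,i_k$, it therefore contains a box of $i_1\cdots i_k$ sites. This product is at most $m_0$.
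\end{proof}

\section{Proving the corner factorization (Theorem~\ref{thm:factor})}\label{sec:factor}

Put $q=\ell^{k+1}$ and $N=2(2\ell)^kq$. Then $N\le\ell^C$ and $(1+N/D)^{|B|}\le2$.

Consider the shapes with given values of $m$ and $g$, and let $\nu=C(m^{1-1/k}+g)$ be the bound of Lemma~\ref{lem:cover}. This number controls both losses in our estimate.
\begin{enumerate}
\item A run is specified by its layer, its two endpoints and its type, so there are at most $\ell^C$ possible runs. The covering runs determine the shape, because every vertex outside them has type zero. Hence there are at most $\ell^{C\nu}$ such shapes.
\item Each component counted by $\kappa(\alpha)$ contains a covering run, so $\kappa(\alpha)\le\nu$.
\end{enumerate}
By \eqref{eq:wick}, $\rho_B-\sigma_B$ is the sum of $M_\alpha$ over the shapes with $S(\alpha)\not\subseteq Y$. Lemmas~\ref{lem:shape}, \ref{lem:weight} and~\ref{lem:cover} give
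\[
\norm{\rho_B-\sigma_B}_N\le\sum_{\substack{m\ge1,\ g\ge0\\ m>m_0\text{ or }g\ge1}}\ell^{C(m^{1-1/k}+g)}\,2^{-m/4}D^{-g}.
\]
By Young's inequality, $\ell^{Cm^{1-1/k}}\le2^{m/40}\exp(C\log^k\ell)=2^{m/40}D^{o(1)}$. Summing the two geometric series, we get
\[
\norm{\rho_B-\sigma_B}_N\le D^{o(1)}\big(2^{-9m_0/40}+D^{-1}\big)\le D^{-9/800+o(1)}.
\]

The matrix $\rho_B-\sigma_B$ has degree at most $2(2\ell)^k$ and dimension at most $D^{2k(2\ell)^{k-1}}\le2^{C\ell^k}$. By Lemma~\ref{lem:trace}, its norm exceeds twice the last bound with probability at most $2^{C\ell^k}4^{-q}\le D^{-3}$. Together with Corollary~\ref{cor:corner}, this shows that with probability at least $1-2D^{-3}$,
\[
\big\lVert\sigma_B^{-1/2}(\rho_B-\sigma_B)\sigma_B^{-1/2}\big\rVert\le D^{-9/800+o(1)}\le\delta .
\]
So $B$ is good. \qed

\section{Applications of the corner factorization}\label{sec:appl}

\subsection{Partitioning the torus}

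Partition each cycle $\ZZ_n$ into $\lfloor n/\ell\rfloor$ intervals with lengths in $[\ell,2\ell]$. This partitions the torus into blocks. Call a point where $2^k$ blocks meet a \emph{junction}. Two blocks are \emph{adjacent} if they share a junction.

Cut each interval into two nearly equal halves, and assign each site to the junction determined by the halves that contain its coordinates. The two endpoints of an edge between blocks are assigned to the same junction. Let $\Omega$ be the tensor product of the $\omega_e$ over all edges between blocks. Indexing junctions by $z$, we obtain factorizations
\[
\cH_B=\bigotimes_{z\in B}\cH_{B,z},\qquad \sigma_B=\bigotimes_{z\in B}\sigma_{B,z},\qquad \Omega=\bigotimes_z\Omega_z,\quad \Omega_z\in\bigotimes_{B\ni z}\cH_{B,z}.
\]
Moreover, $\Psi=(\bigotimes_BT_B)\Omega$.

In the invariant model, whether a block is good depends only on its side lengths. By Theorem~\ref{thm:factor}, with probability at least $1-(\ell+1)^kD^{-2}\ge1-1/D$, all blocks are good for all $n$. We prove Theorem~\ref{thm:ti} on this event. In the independent model, the blocks of the partition are good independently of each other.

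\subsection{The spectral gap}

We use the following fact from \cite[Lemma 6.3]{FNW}. Let $P,Q$ be orthogonal projections, and let $P\wedge Q$ project onto the intersection of their ranges. Then $p=I-P$ and $p'=I-Q$ satisfy
\begin{equation}\label{eq:fnw}
pp'+p'p\succeq-\norm{PQ-P\wedge Q}\,(p+p').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ti}, part 1]
Put $K_B=(\sigma_B^{-1/2}\rho_B\sigma_B^{-1/2})^{1/2}$. Then $\norm{K_B-I}\le\delta$, and $T_B=V_BK_B\sigma_B^{1/2}$ for an isometry $V_B$. With $\Phi_z=(\bigotimes_{B\ni z}\sigma_{B,z}^{1/2})\Omega_z\ne0$, we have
\[
\Psi=\Big(\bigotimes_BV_BK_B\Big)\bigotimes_z\Phi_z .
\]
Let $U_z\subseteq\bigotimes_{B\ni z}\cH_B$ consist of the vectors that have $\Phi_z$ as a tensor factor. Let $p_z$ project onto the orthogonal complement of $(\bigotimes_{B\ni z}V_BK_B)U_z$, and put $H'=\sum_zp_z$.

The blocks around $z$ form a box. Let $B(z)$ be the cube of side $4\ell$ with the same lowest corner. It contains the box, and $p_z$ vanishes on the range of $T_{B(z)}$. Hence $h_{B(z)}\succeq p_z$. The cubes $B(z)$ are distinct, so $H\succeq H'$. Since $H\Psi=0$, it suffices to prove the statement for $H'$.

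The projections $V_BV_B^*$ commute with every $p_z$. On a joint eigenspace where one of them vanishes, some $p_z$ is the identity, so $H'\succeq I$. We use the $V_B$ to identify the remaining joint eigenspace with $\bigotimes_B\cH_B$, and we extend each $U_z$ by the other tensor factors. The subspaces $U_z$ intersect in the span of $\bigotimes_z\Phi_z$. So the kernel of $H'$ is spanned by $\Psi$.

Let $z\ne z'$ share a block. Let $K$ be the tensor product of the $K_B$ over the blocks at $z$ or $z'$, so that $\norm{K-I}\le C\delta$. The kernels of $p_z$ and $p_{z'}$ are $KU_z$ and $KU_{z'}$, and their intersection is $K(U_z\cap U_{z'})$. Applying $K$ to a subspace changes its orthogonal projection by at most $C\delta$ in norm. The projections onto $U_z$ and $U_{z'}$ commute, so \eqref{eq:fnw} gives
\[
p_zp_{z'}+p_{z'}p_z\succeq-C\delta\,(p_z+p_{z'}).
\]
Each junction shares a block with $3^k-1$ others. All other pairs of terms act on disjoint blocks, so their products are positive semidefinite. Therefore $H'^2\succeq(1-C\delta)H'$, and every nonzero eigenvalue of $H'$ is at least $1/2$.
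\end{proof}

\subsection{Decay of correlations}

The next lemma allows blocks that are not good, so it covers both models. Let $\cB_0$ and $\cB_1$ be disjoint connected sets of at most $2^k$ blocks each. For every other block fix $\tau_B\in\{\rho_B,I\}$. For operators $X$ on $\bigotimes_{B\in\cB_0}\cH_B$ and $W$ on $\bigotimes_{B\in\cB_1}\cH_B$, put
\[
Z(X,W)=\Big\langle\Omega,\Big(X\otimes W\otimes\bigotimes_B\tau_B\Big)\Omega\Big\rangle .
\]
Define
\[
\Xi(\cB_0,\cB_1)=\sum_\Gamma2^{|\Gamma|}(3\delta)^{j(\Gamma)}.
\]
Here $\Gamma$ ranges over connected sets of blocks that contain $\cB_0\cup\cB_1$, and $j(\Gamma)$ counts the good blocks of $\Gamma$ outside $\cB_0\cup\cB_1$.

\begin{lemma}\label{lem:mix}
Let $X,X',W,W'$ be positive semidefinite. Put $P=Z(X,W)Z(X',W')$ and $Q=Z(X',W)Z(X,W')$. Then $|P-Q|\le\Xi(\cB_0,\cB_1)\,(P+Q)$.
\end{lemma}
\begin{proof}
We can write $P-Q$ as an expectation in $\Omega\otimes\Omega$. The operator on $\cB_0$ is $X\otimes X'-X'\otimes X$, the operator on $\cB_1$ is $W\otimes W'$, and each other block carries $\tau_B\otimes\tau_B$.

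For a good block $B\notin\cB_0\cup\cB_1$, let $\pi_B=\sigma_B$ if $\tau_B=\rho_B$, and let $\pi_B=I$ otherwise. Write
\[
\tau_B\otimes\tau_B=\pi_B\otimes\pi_B+F_B,\qquad\text{so that}\qquad \pm F_B\preceq3\delta\,\pi_B\otimes\pi_B .
\]
Expand the product over these blocks. In each term, mark every block except those where $\pi_B\otimes\pi_B$ was chosen. Let $\Gamma$ be the component of marked blocks that contains $\cB_0$, and add up the terms with the same $\Gamma$. In this sum, the $j(\Gamma)$ good blocks of $\Gamma$ carry $F_B$, the neighbors of $\Gamma$ carry $\pi_B\otimes\pi_B$, and all other blocks carry their original operators.

Each $\pi_B$ is a tensor product over junctions. So the contribution of $\Gamma$ is a product of two factors, one from the junctions of $\Gamma$ and one from the other junctions. If $\Gamma$ does not contain $\cB_1$, then exchanging the two copies changes the sign of the first factor, which is therefore zero.

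Otherwise we use the fact that $\pm E_i\preceq E_i'$ for all $i$ implies $\pm\bigotimes E_i\preceq\bigotimes E_i'$. We dominate the operator on $\cB_0$ by $X\otimes X'+X'\otimes X$. We use $\pi_B\preceq(1-\delta)^{-1}\tau_B$ on the at most $3^k|\Gamma|$ good blocks in or next to $\Gamma$. The contribution of $\Gamma$ is then at most
\[
(3\delta)^{j(\Gamma)}(1-\delta)^{-2\cdot3^k|\Gamma|}(P+Q)\le2^{|\Gamma|}(3\delta)^{j(\Gamma)}(P+Q)
\]
in absolute value.
\end{proof}

Suppose that every $\Gamma$ in the definition of $\Xi$ has at least $s_0$ blocks outside $\cB_0\cup\cB_1$. The adjacency graph has bounded degree, so at most $C^{s+1}$ of these sets have exactly $s$ such blocks. In the independent model, each such block contributes an independent factor with mean at most $3\delta+D^{-2}\le4\delta$. Hence
\begin{equation}\label{eq:xi}
\E\,\Xi(\cB_0,\cB_1)\le C(C\delta)^{s_0}.
\end{equation}
When all blocks are good, the same bound holds without the expectation.

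\begin{proof}[Proof of the correlation bounds in Theorems~\ref{thm:ti} and~\ref{thm:ind}]
Let $\cB_0$ and $\cB_1$ consist of the blocks that meet the supports of $O$ and $O'$, and put $T_i=\bigotimes_{B\in\cB_i}T_B$. Apply Lemma~\ref{lem:mix} with all $\tau_B=\rho_B$ and
\[
X=T_0^*(I+O)T_0,\quad X'=T_0^*T_0,\quad W=T_1^*(I+O')T_1,\quad W'=T_1^*T_1 .
\]
Dividing by $\norm\Psi^4$ gives $|\Cov(O,O')|\le8\,\Xi(\cB_0,\cB_1)$. We may take $s_0\ge t/(2\ell)-2\ge t/(3\ell)$. For large $D$ we have $8C(C\delta)^{s_0}\le D^{-s_0/200}$. This is at most $e^{-ct}$, because $\ell\le C\log D$.
\end{proof}

\subsection{Efficient contraction}

\begin{proof}[Proof of the algorithmic statements in Theorems~\ref{thm:ti} and~\ref{thm:ind}]
Both tasks reduce to ratios of two contractions that differ only on a set $\cB_0$, with $\rho_B$ or $I$ on every other block.
\begin{enumerate}
\item For an observable, the operators $T_0^*(2I+O)T_0$ and $T_0^*T_0$ on $\cB_0$ give the ratio $2+\langle O\rangle\in[1,3]$.
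\item For the norm, start with $I$ on every block, which gives the value $1$. Change the blocks to $\rho_B$ one at a time. This writes $\norm\Psi^2$ as a product of at most $n^k$ ratios.
\end{enumerate}
All these contractions are positive, since each is at least a positive multiple of $\norm\Psi^2$.

To approximate a ratio, the algorithm puts $I$ on all blocks at distance more than $R\ge1$ from $\cB_0$ in the adjacency graph, and evaluates the resulting ratio exactly. The remaining network has side $O(R\ell)$. Contracting it site by site in lexicographic order keeps $O((R\ell)^{k-1})$ bond indices open. For fixed $k,d,D$ this takes $\exp(O(R^{k-1}))$ operations.

To bound the error, make the replacements one block at a time. Let $\Sigma$ be the sum of $\Xi(\cB_0,\{B\})$ over the distant blocks $B$. If $\Sigma\le1/2$, then by Lemma~\ref{lem:mix} the replacement at $B$ changes the logarithm of the ratio by at most $3\,\Xi(\cB_0,\{B\})$. So the total change is at most $3\Sigma$. By \eqref{eq:xi},
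\[
\E\,\Sigma\le\sum_{s\ge R}C(s+1)^{k-1}(C\delta)^s\le2^{-R},
\]
and $\Sigma\le2^{-R}$ when all blocks are good.

Take $R=\lceil C\log(1/\epsilon)\rceil$ for an observable and $R=\lceil C\log(n/\epsilon)\rceil$ for the norm. The sum of $\Sigma$ over all ratios used is then at most $\epsilon^2/100$. This holds deterministically when all blocks are good, and in expectation in the independent model. In the second case, Markov's inequality shows that the sum is at most $\epsilon/100$ with probability at least $1-\epsilon$. The claimed accuracy and running times follow.
\end{proof}

\section{Conclusion and further studies}

We showed that at large bond dimension, a block of Gaussian tensors is nearly an isometry once its corners are accounted for. This holds for every physical dimension $d\ge2$. It gives a spectral gap in the invariant model, and decay of correlations and contraction algorithms in both models.

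Two questions remain. The first is whether independent random PEPS can be contracted efficiently at every bond dimension, as predicted in \cite{GG}. The second is to find the true correlation length as a function of $d$ and $D$. Our bound on it is a constant, and we have not tried to optimize it.

\end{document}
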